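# The Onsager–Machlup functional of hypoelliptic diffusions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute, up to a factor $1+o(1)$, the probability that a hypoelliptic diffusion stays in a thin Carnot–Carathéodory tube around a path of finite energy. The formula holds for step-two Hörmander systems of constant rank along the path, with arbitrary drift. We also determine the Onsager–Machlup functional of every Carnot group. The classical Lagrangian turns out to be wrong outside the elliptic case: it must be corrected by an *added mass*, which we identify. On three-dimensional contact manifolds we obtain the analogue of the Riemannian formula, including its curvature term. For Hörmander systems of any step, with singular points allowed, we find the exact exponential rate.

## 1. Introduction and results

Let $M$ be an $n$-manifold with a smooth positive measure $m$. Let $X_1,\dots,X_k,b$ be smooth vector fields, which may depend smoothly on $t\in[0,T]$. Put
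$$\Delta f=\sum_i\operatorname{div}\big((X_if)X_i\big),\qquad Xf=(X_1f,\dots,X_kf),\qquad X_v=\sum_i v_iX_i .$$
Let $\xi$ be the diffusion with generator $\frac12\Delta+b$. Every Stratonovich equation with smooth coefficients has a generator of this form.

A *skeleton* is a path $\gamma:[0,T]\to M$ with $\gamma_0=\xi_0$ and
$$\dot\gamma_t=(b+X_{\phi_t})(t,\gamma_t),\qquad \phi\in L^2([0,T];\mathbb R^k).$$
We always take $\phi_t$ of minimal norm. Let $d_t$ be the Carnot–Carathéodory distance of the fields $X_i(t,\cdot)$. We study
$$P_\varepsilon(\gamma)=\mathbb P\big(d_t(\gamma_t,\xi_t)<\varepsilon\text{ for all }t\le T\big)\qquad\text{as }\varepsilon\to0 .$$

### Previous results

In the Riemannian case, Takahashi–Watanabe [TW] and Fujita–Kotani [FK] proved
$$P_\varepsilon(\gamma)\sim Ce^{-\lambda T/\varepsilon^2}\exp\Big(-\int_0^T\big[\tfrac12|\dot\gamma-b|^2+\tfrac12\operatorname{div}b-\tfrac1{12}\mathrm{Scal}\big]dt\Big).\tag{1.1}$$
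The integral is the Onsager–Machlup functional. Under Hörmander's condition, the best results we know of are the following.

- Bally, Caramellino and Pigato [BCP] prove bounds of the form $e^{-C/\varepsilon^2}\le P_\varepsilon\le e^{-c/\varepsilon^2}$ in step two, with unmatched constants. Pigato [P] proves similar bounds for a planar weak Hörmander system.
- Carfagnini and Gordina [CG1] obtain sharp asymptotics for the constant path on Carnot groups. With Teplyaev [CGT] they prove a small deviation principle on $SU(2)$, and conjecture an extension to more general sub-Riemannian diffusions.
- On the Heisenberg group, [CG2] obtains the classical action $\frac12\int|\dot\gamma|^2$ for a "horizontal semi-metric" on path space. Those tubes are Cameron–Martin shifts of the centred tube, not tubes for a distance on the group.

Metric tubes behave differently. On the Heisenberg group, the vertical coordinate of $\gamma_t^{-1}\xi_t$ is the Lévy area of $W-\gamma$ plus $\int_0^t(W-\gamma)\wedge\dot\gamma\,ds$. The second term is a drift in a noiseless direction, so no Girsanov transform removes it. We show that it changes the action.

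### Results

Let $\hat X^t=(\hat X_i^t)$ be the nilpotent approximation at $(t,\gamma_t)$; see [Be]. It lives on $\mathbb R^n$, with dilations $\delta_r$ and with the Lebesgue measure obtained by blowing up $m$. Let $\hat B_t$ be its unit ball at $0$. Let $\hat\lambda_t$ be the first Dirichlet eigenvalue of $\hat H_t=-\frac12\sum_i(\hat X_i^t)^2$ on $\hat B_t$. Let $\psi_t>0$ be the $L^2$-normalized eigenfunction, extended by zero. For a vector field $V$, define
$$q_t(V)=\sup_{g\in C^\infty(\mathbb R^n)}\int\big(2Vg-|\hat X^tg|^2\big)\psi_t^2\ \in[0,\infty].\tag{1.2}$$
This is the best constant in $(\int\psi_t^2Vg)^2\le q_t(V)\int\psi_t^2|\hat X^tg|^2$. By duality, it is the least mean square speed of a *horizontal* velocity field that moves the density $\psi_t^2$ as $V$ does.

Put $\mathcal D_t=\operatorname{span}\{X_i(t,\gamma_t)\}$. In step two the tangent space has coordinates $(y',y'')\in\mathcal D_t\oplus(T_{\gamma_t}M/\mathcal D_t)$. If $\dim\mathcal D_t$ is constant, define for a.e. $t$ a linear map $S_t:\mathcal D_t\to T_{\gamma_t}M/\mathcal D_t$ and a vector field $Z_t$ by
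$$S_tX_i=[X_i,\partial_t+b+X_v](t,\gamma_t)\big|_{v=\phi_t}\bmod\mathcal D_t,\qquad Z_t(y)=(0,S_ty').$$
For time-independent fields and horizontal $b$, this is $S_ty'=[y',\dot\gamma_t]\bmod \mathcal D_t$.

**Theorem 1 (step two).** *Suppose that $\dim\mathcal D_t$ is constant, and that the $X_i$ and $[X_i,X_l]$ span the tangent space at every $(t,\gamma_t)$. Let $\Lambda_t(\varepsilon)$ be the first Dirichlet eigenvalue of $-\frac12\Delta$, at time $t$, on $\{d_t(\gamma_t,\cdot)<\varepsilon\}$. Then*
$$P_\varepsilon(\gamma)\sim\psi_0(0)\Big(\int\psi_T\Big)\exp\Big(-\int_0^T\Big[\Lambda_t(\varepsilon)+\tfrac12|\phi_t|^2+\tfrac12\operatorname{div}b(t,\gamma_t)+\tfrac12q_t(Z_t)\Big]dt\Big).$$
*Moreover $q_t(Z_t)\le C|S_t|^2$, and $q_t(Z_t)=0$ only if $S_t=0$.*

In the Riemannian case $Z_t=0$, and the classical expansion $\Lambda_t=\lambda\varepsilon^{-2}-\mathrm{Scal}/12+o(1)$ gives (1.1).

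Next let $M$ be a Carnot group of homogeneous dimension $Q$, with Haar measure. Let $X_i$ be a left-invariant orthonormal frame of the first layer, and $X_i^R$ the corresponding right-invariant fields. A *gauge* is a continuous function $N$, positive off the identity, with $N(\delta_ry)=|r|N(y)$ for all real $r\ne0$. Examples are the Carnot–Carathéodory norm and, for $Q\ge3$, Folland's gauge $\Gamma^{1/(2-Q)}$. Here $\Gamma$ is the Green function of $-\frac12\Delta$ [F].

Define $\lambda,\psi,q$ as above from the ball $\{N<1\}$. The **added mass** is
$$\mathcal A(v)=q(X_v-X_v^R).$$

**Theorem 2 (Carnot groups of any step).** *Let $b$ be horizontal, and let $\dot\gamma=X_{v_t}$ with $v\in L^2$. For every gauge $N$,*
$$\lim_{\varepsilon\to0}e^{\lambda T/\varepsilon^2}\,\mathbb P\Big(\sup_{t\le T}N(\gamma_t^{-1}\xi_t)<\varepsilon\Big)=\psi(0)\Big(\int\psi\Big)\exp\Big(-\frac12\int_0^T\big[|\dot\gamma-b|^2+\operatorname{div}b+\mathcal A(v_t)\big]dt\Big).$$
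*We have $\mathcal A(v)=0$ if and only if $v$ is central. The form $\mathcal A$ is finite for every gauge in step two, and for Folland's gauge in every step.*

So the classical Lagrangian is correct on a Carnot group if and only if the group is abelian.

**Theorem 3 (contact manifolds).** *There are universal constants $C,\lambda,a\in(0,\infty)$ and $c\in\mathbb R$ with the following property. On every three-dimensional contact sub-Riemannian manifold with Popp's volume, for every horizontal $b$ and every skeleton $\gamma$,*
$$P_\varepsilon(\gamma)\sim Ce^{-\lambda T/\varepsilon^2}\exp\Big(-\int_0^T\big[\tfrac12|\dot\gamma-b|^2+\tfrac a2|\dot\gamma|^2+\tfrac12\operatorname{div}b-c\,\kappa(\gamma_t)\big]dt\Big).$$
*Here $\kappa$ is the sub-Riemannian scalar curvature of* [BBL].

**Theorem 4 (any step, singular points allowed).** *Let the $X_i$ be time-independent and bracket generating, and let $b=\sum b_iX_i$ with smooth $b_i$. For every skeleton,*
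$$\lim_{\varepsilon\to0}\varepsilon^2\log P_\varepsilon(\gamma)=-\int_0^T\hat\lambda_t\,dt .$$

We do not evaluate $a$ and $c$. Nor do we decide whether $\mathcal A$ is finite for the Carnot–Carathéodory norm in step at least three. Theorem 2 holds in either case, with $e^{-\infty}=0$.

**Method.** The upper bound uses Davies's exponential weights [D]. The lower bound uses a logarithmic functional in the manner of Nash [N]. The main difficulty is that the balls are not smooth and move in non-horizontal directions, while the exponent is needed to relative precision $o(\varepsilon^2)$. We handle this by a subelliptic version of Savaré's one-sided difference quotients [S].

## 2. The moving frame

Sections 2–4 treat Theorems 1 and 2 together. For Theorem 2, $P_\varepsilon$ denotes the probability appearing there, $\Lambda_t(\varepsilon)=\lambda\varepsilon^{-2}$, and $Z_t=X_{v_t}-X^R_{v_t}$. Put
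$$\omega_t=1+|\phi_t|,\qquad \hat V_t=-\hat X^t_{\phi_t}+Z_t .$$
Bounds $O(\cdot)$ on vector fields hold in every $C^l$ norm on compact sets.

**Carnot groups.** Use exponential coordinates and set $Y_t=\delta_\varepsilon^{-1}(\gamma_t^{-1}\xi_t)$. Its generator is
$$\tfrac12\varepsilon^{-2}\Delta^{\varepsilon,t}+\varepsilon^{-1}V^{\varepsilon,t}.\tag{2.1}$$
Here $\Delta^{\varepsilon,t}$ is built from $X^{\varepsilon,t}=X$ and Lebesgue measure, and
$$V^{\varepsilon,t}=\sum_ib_i(t,\gamma_t\delta_\varepsilon y)X_i-X^R_{v_t}=\hat V_t+O(\varepsilon).$$

**Step two.** Choose a smooth family of charts along a smooth curve uniformly close to $\gamma$. Make them volume preserving by replacing the last coordinate with a primitive of the density of $m$. This changes $b$ by a divergence-free field and preserves the space-time field $\partial_t+b$. So it preserves every quantity in Theorem 1, and we may work in $\mathbb R^n$ with Lebesgue measure.

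The orthogonal projection $\Pi_t$ onto $\mathcal D_t$ has constant rank $n'$, so $|\dot\Pi_t|\le C\omega_t$. Solving $\dot A=[\dot\Pi,\Pi]A$ gives orthogonal matrices with $A_t(\mathbb R^{n'}\times0)=\mathcal D_t$ and $|\dot A_t|\le C\omega_t$. Put $\delta_\varepsilon y=(\varepsilon y',\varepsilon^2y'')$ and $x=\gamma_t+A_t\delta_\varepsilon y$. In the coordinates $y$, the process has generator (2.1), where
$$X_i^{\varepsilon,t}=\varepsilon\delta_\varepsilon^{-1}A_t^{-1}X_i(t,x),\qquad V^{\varepsilon,t}=\varepsilon\delta_\varepsilon^{-1}A_t^{-1}\big(b(t,x)-\dot\gamma_t-\dot A_t\delta_\varepsilon y\big).$$

We have $X_i(t,\gamma_t)=A_t(a_i(t),0)$ for some $a_i(t)\in\mathbb R^{n'}$. By Taylor's formula, $X^{\varepsilon,t}$ is therefore smooth in $\varepsilon$ up to $0$, and $\partial_tX^{\varepsilon,t}=O(\omega_t)$. Its value at $\varepsilon=0$ is the nilpotent approximation. This has the form $\hat X_i^t=(a_i,B_iy')$ with matrices $B_i$, and has step at most two everywhere.

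Put $G=b+X_{\phi_t}$, so that $b(x)-\dot\gamma=G(x)-G(\gamma)-X_\phi(x)$. Then
$$V^{\varepsilon,t}=-\hat X^t_{\phi_t}+\Big(0,\big[A_t^{-1}(DG\,A_t-\dot A_t)(y',0)\big]''\Big)+O(\varepsilon\omega_t).$$
Modulo $\mathcal D_t$ we have $\dot A_t(a_i,0)\equiv\partial_tX_i+DX_i\,G$. So the middle term is $Z_t$, which also shows that $S_t$ is well defined. Finally, $\varepsilon^{-1}\operatorname{div}V^{\varepsilon,t}=\operatorname{div}b(t,x)$.

**Passing to a torus.** Fix a cube whose interior contains all the rescaled balls of radius $4$, and embed it in a large flat torus $\mathbb T$. Cut off the $X_i^{\varepsilon,t}$ far from the cube. Add fixed multiples of the coordinate fields, vanishing on the cube, so that the bracket condition holds on $\mathbb T$ with the same step.

The field $\hat V_t$ is divergence free. Extend it to a divergence-free field $V^{0,t}$ on $\mathbb T$ by cutting off a potential; for $n=1$ it is constant. Cut off the remainder $V^{\varepsilon,t}-\hat V_t$.

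Let $F^{\varepsilon,t}$ be the minimum of $9$ and the squared distance from $0$ for the system $X^{\varepsilon,t}$. For Theorem 2, let $F=\min(N^2,9)$. For small $\varepsilon\ge0$ the following hold on $\mathbb T$.

- **(a)** The systems $X^{\varepsilon,t}$ form a $C^\infty$-compact bracket-generating family, with $\partial_\varepsilon X=O(1)$ and $\partial_tX=O(\omega_t)$.
- **(b)** $V^{0,t}=O(\omega_t)$ and $V^{\varepsilon,t}=V^{0,t}+O(\varepsilon\omega_t)$. Thus $\varepsilon^{-1}\operatorname{div}V^{\varepsilon,t}=O(\omega_t)$. On the cube this function tends uniformly to $\operatorname{div}b(t,\gamma_t)$.
- **(c)** $F^{\varepsilon,t}(y)$ is jointly continuous (in step two, see Lemma 6.1). If $Y$ has generator (2.1) and $Y_0=0$, then $P_\varepsilon=\mathbb P(\sup_tF^{\varepsilon,t}(Y_t)<1)$.

Write $\|\cdot\|_s$ for the norm of the Euclidean Sobolev space $H^s(\mathbb T)$, and $\|\cdot\|=\|\cdot\|_0$. We use the classical subelliptic estimate (see [RS])
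$$\|v\|_{s+\sigma}\le C_s(\|Xv\|_s+\|v\|_s),\qquad s\ge0.\tag{2.2}$$
Here $\sigma>0$, and $\sigma=\frac12$ in step two.

The constant is uniform over the family (a). Only step two needs comment, since otherwise the system is fixed. Let $P=(1-\Delta_{\mathbb T})^{-1/2}[X_i,X_l]$, an operator of order zero. One integration by parts gives
$$\|[X_i,X_l]v\|_{-1/2}^2=\langle[X_i,X_l]v,Pv\rangle\le C(\|Xv\|+\|v\|)^2,$$
uniformly over the family. This is the case $s=0$. Commuting with $(1-\Delta_{\mathbb T})^{s/2}$ gives the other cases.

Since $\phi_t$ has minimal norm, some linear function $\ell$ of the first-layer coordinates satisfies $\hat X^t\ell=\phi_t$. Also $Z_t\ell=0$. Replacing $g$ by $g-\ell$ in (1.2) gives
$$q_t(\hat V_t)=|\phi_t|^2+q_t(Z_t).$$
The asymptotic formulas of Theorems 1 and 2 therefore both say that
$$P_\varepsilon\,e^{\int_0^T\Lambda_t(\varepsilon)dt}\to\psi_0(0)\Big(\int\psi_T\Big)e^{-I},\qquad I=\frac12\int_0^T\big[q_t(\hat V_t)+\operatorname{div}b(t,\gamma_t)\big]dt.\tag{2.3}$$

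## 3. Soft walls

We replace killing by a steep smooth potential. Fix a smooth nondecreasing $\beta$ with $\beta=0$ on $(-\infty,-4]$ and $\beta=1$ on $[-3,\infty)$. Let $F_j$ be a mollification of $F$ in $y$, at a scale at most $1/j$ and independent of $t$, with $|F_j-F|\le1/j$. Put
$$U=L\,\beta\big(j(F_j-1)\big),\qquad H=-\tfrac12\Delta^{\varepsilon,t}+U,\qquad\mathcal E(v)=\tfrac12\|Xv\|^2+\int Uv^2 .$$
Thus $U=0$ on $\{F\le1-5/j\}$, and $U=L$ on $\{F\ge1-2/j\}$. We often omit $\varepsilon$ and $t$.

Let $\lambda^{\varepsilon,t}$ be the first eigenvalue of $H$, and $\Psi^{\varepsilon,t}$ the normalized ground state. It is smooth and positive, by hypoellipticity and the strong maximum principle. Define
$$\mathcal U_{s,t}f(y)=\mathbb E_{s,y}\Big[\exp\Big(-\varepsilon^{-2}\int_s^tU^{\varepsilon,r}(Y_r)\,dr\Big)f(Y_t)\Big].$$
For smooth $f$, the function $u_s=\mathcal U_{s,t}f$ is smooth in $y$, absolutely continuous in $s$, and solves
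$$\partial_su=\varepsilon^{-2}Hu-\varepsilon^{-1}Vu.\tag{3.1}$$

**Lemma 3.1.** *For each small $\varepsilon$ there are $j,L\ge\varepsilon^{-3}$ such that*
$$|\mathcal U_{0,T}1(0)-P_\varepsilon|\le e^{-1/\varepsilon^3},\qquad\int_0^T|\varepsilon^{-2}\lambda^{\varepsilon,t}-\Lambda_t(\varepsilon)|\,dt\le\varepsilon .$$

*Proof.* Fix $j$ and let $L\to\infty$. Then $\mathcal U_{0,T}1(0)$ decreases to a limit between $\mathbb P(\sup_tF(Y_t)\le1-5/j)$ and $P_\varepsilon$.

The eigenvalue increases to a limit between the Dirichlet eigenvalues of $\{F<1\}$ and of $\{F<1-5/j\}$. For the lower estimate, note that the ground states are precompact in $L^2$ by (2.2). Any limit has compact support in $\{F<1\}$, so it belongs to the Dirichlet form domain by Friedrichs' lemma.

As $j\to\infty$, the two bounds converge to each other in both cases. The eigenvalues are bounded uniformly in $t$, so dominated convergence applies. ∎

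We fix such $j(\varepsilon)$ and $L(\varepsilon)$.

Let $\hat{\mathcal E}(v)=\frac12\|\hat X^tv\|^2$, and let $\mathcal F_t$ be the closure of $C_c^\infty(\hat B_t)$ in the form norm. The ball $\hat B_t$ is star-shaped under the dilations, hence connected. So $\hat\lambda_t$ is simple, and $\psi_t$ is smooth and positive in $\hat B_t$. It is bounded because the heat kernel is bounded on $\hat B_t\times\hat B_t$.

**Lemma 3.2.** *Consider a sequence of data with $X\to X^{0,t}$ in $C^\infty$, $F\to F^{0,t}$ uniformly, and $j,L\to\infty$.*

1. *A sequence $v$ with $\mathcal E(v)+\|v\|^2$ bounded has a subsequence converging in $L^2$ to some $\bar v\in\mathcal F_t$, with $Xv\rightharpoonup\hat X^t\bar v$.*
2. *Each eigenvalue of $H$ converges to the corresponding eigenvalue of $\hat H_t$.*
3. *If $v\ge0$, $\|v\|=1$ and $\mathcal E(v)\to\hat\lambda_t$, then $v\to\psi_t$ and $Xv\to\hat X^t\psi_t$ in $L^2$, and $\int Uv^2\to0$.*

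*Proof.* Compactness follows from (2.2). The limit $\bar v$ vanishes outside the closed unit ball, and $\hat X^t\bar v\in L^2$. For $r>1$, the function $\bar v\circ\delta_r$ has compact support in $\hat B_t$, so it lies in $\mathcal F_t$. By homogeneity it converges to $\bar v$ in the form norm as $r\downarrow1$. This proves 1.

For fixed $v\in C_c^\infty(\hat B_t)$ we have $\mathcal E(v)\to\hat{\mathcal E}(v)$. Together with 1, the min–max principle gives 2.

In 3, every limit is a nonnegative normalized minimizer, so it equals $\psi_t$. Convergence of the energies gives the remaining claims. ∎

By compactness of $[0,T]$, the gap between the first two eigenvalues of $H$ is bounded below, uniformly in $t$ and small $\varepsilon$. The same bound holds for $\hat H_t$. We also use the ground state identity
$$\int\Psi^2|Xg|^2=2\big(\mathcal E(\Psi g)-\lambda^{\varepsilon,t}\|\Psi g\|^2\big),\tag{3.2}$$
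and its analogue for $\psi_t$.

## 4. The upper bound and the two ends of the tube

Take any times $s_\varepsilon\to0$ and $t_\varepsilon\to T$, and put
$$\mathcal T_\varepsilon=\exp\Big(\varepsilon^{-2}\int_{s_\varepsilon}^{t_\varepsilon}\lambda^{\varepsilon,t}dt\Big)\,\mathcal U_{s_\varepsilon,t_\varepsilon}.$$

**Proposition 4.1.** $\ \limsup_{\varepsilon\to0}\|\mathcal T_\varepsilon\|_{L^2\to L^2}\le e^{-I}$.

**Proposition 4.2.** $\ \liminf_{\varepsilon\to0}\langle\psi_0,\mathcal T_\varepsilon\psi_T\rangle\ge e^{-I}$.

Proposition 4.2 is proved in Sections 5 and 6.

*Proof of Proposition 4.1.* Fix $g\in C^\infty([0,T]\times\mathbb T)$. Let $u$ solve (3.1) and put $w=e^{\varepsilon g}u$. Integration by parts gives
$$\frac12\frac d{dt}\|w\|^2=\varepsilon^{-2}\mathcal E(w)+\int Ww^2,\qquad W=Vg-\tfrac12|Xg|^2+\tfrac1{2\varepsilon}\operatorname{div}V+\varepsilon\partial_tg .$$
Let $\varepsilon^{-2}\lambda^{\varepsilon,t}+\mu^\varepsilon_t$ be the minimum of the right side over $\|w\|=1$. Then
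$$\|\mathcal T_\varepsilon\|\le\exp\Big(2\varepsilon\|g\|_\infty-\int_{s_\varepsilon}^{t_\varepsilon}\mu_t^\varepsilon\,dt\Big).$$

By (b), $|W|\le C\omega_t$, so $|\mu_t^\varepsilon|\le C\omega_t$. For fixed $t$, the positive minimizer has $\mathcal E(w)\le\lambda^{\varepsilon,t}+C\varepsilon^2\omega_t$. By Lemma 3.2 it converges to $\psi_t$. Hence
$$\mu_t^\varepsilon\to G_t(g(t,\cdot))+\tfrac12\operatorname{div}b(t,\gamma_t),\qquad G_t(g)=\int\big(\hat V_tg-\tfrac12|\hat X^tg|^2\big)\psi_t^2 ,$$
and the time integrals converge.

It remains to optimize over $g$. Take a $C^1$-dense sequence of smooth functions $g_1=0,g_2,\dots$ on $\mathbb T$. Given $p$, partition $[0,T]$ according to which $g_l$ with $l\le p$ maximizes $G_t$. Approximate the indicators of the pieces, boundedly and a.e., by smooth functions. This shows
$$\sup_g\int_0^T G_t(g(t,\cdot))\,dt\ge\int_0^T\max_{l\le p}G_t(g_l)\,dt .$$
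As $p\to\infty$, the right side increases to $\frac12\int_0^T q_t(\hat V_t)\,dt$. ∎

*Proof of (2.3) from the two propositions.* Fix $K\ge1$.

**Compactness at the ends.** For a smooth probability density $p(0)$, put $p(a)=\mathcal U^*_{0,a\varepsilon^2}p(0)$. Then $\|p(a)\|_{L^1}\le1$ and
$$\frac d{da}\|p\|^2\le-2\mathcal E(p)+C\varepsilon^2\omega_{a\varepsilon^2}\|p\|^2 .$$
Estimate (2.2) gives Nash's inequality
$$\|p\|^{2+4\sigma/n}\le C\big(\mathcal E(p)+\|p\|^2\big)\|p\|_{L^1}^{4\sigma/n}.$$
It follows that $\|p(1)\|\le C$, and then that $\int_1^{K+1}\|p(a)\|_\sigma^2\,da\le C_K$. The constants do not depend on $\varepsilon$ or $p(0)$. By Feller continuity and Fatou's lemma, the bounds also hold when $p(0)$ is the Dirac mass at $0$, which we now assume.

Choose $a_\varepsilon\in[K,K+1]$ with $\|p(a_\varepsilon)\|_\sigma\le C_K$, and put $s_\varepsilon=a_\varepsilon\varepsilon^2$. The same energy estimate for (3.1) gives $a_\varepsilon'\in[K,K+1]$ such that $\|\mathcal U_{t_\varepsilon,T}1\|_\sigma\le C_K$, where $t_\varepsilon=T-a'_\varepsilon\varepsilon^2$.

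Every sequence $\varepsilon\to0$ thus has a subsequence along which $a_\varepsilon\to a$, $a'_\varepsilon\to a'$, and both $p(a_\varepsilon)$ and $\mathcal U_{t_\varepsilon,T}1$ converge in $L^2$.

**Identification of the limits.** On any interval $J$ of length at most $(K+1)\varepsilon^2$,
$$\varepsilon^{-1}\int_J\omega_t\,dt\le\sqrt{K+1}\,\|\omega\|_{L^2(J)}\to0 .$$
So the drift $V$ is negligible on the two end intervals. By stability of stochastic differential equations, the time-rescaled processes converge uniformly in probability to the diffusions $\hat Y$ of the systems $X^{0,0}$ and $X^{0,T}$.

The Feynman–Kac weight tends to $1$ if $\sup F(\hat Y)<1$, and to $0$ if $\sup F(\hat Y)>1$. Equality has probability zero, both from the starting point $0$ and from a.e. starting point. Indeed, let $\tau$ be the exit time from the unit ball. For $r$ near $1$, scaling gives
$$\mathbb P_0\big(\sup_{[0,a]}F<r^2\big)=\mathbb P_0(\tau>a/r^2),\qquad\int\mathbb P_y\big(\sup_{[0,a']}F<r^2\big)dy=\det\delta_r\,\langle1,e^{-a'\hat H_T/r^2}1\rangle .$$
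Both expressions are continuous in $r$.

So the two limits are the Dirichlet heat kernel $\hat p_a(0,\cdot)$ of $\hat H_0$, and $e^{-a'\hat H_T}1$. By the spectral gap, in $L^2$,
$$e^{a\hat\lambda_0}\hat p_a(0,\cdot)=\psi_0(0)\psi_0+O(e^{-cK}),\qquad e^{a'\hat\lambda_T}e^{-a'\hat H_T}1=\Big(\int\psi_T\Big)\psi_T+O(e^{-cK}).$$

**Conclusion.** By the Markov property,
$$\mathcal U_{0,T}1(0)=\langle p(a_\varepsilon),\mathcal U_{s_\varepsilon,t_\varepsilon}\mathcal U_{t_\varepsilon,T}1\rangle.$$
The propositions show that $\mathcal T_\varepsilon$ is bounded and that $\langle\psi_0,\mathcal T_\varepsilon\psi_T\rangle\to e^{-I}$. By Lemma 3.1, every limit point of the left side of (2.3) is therefore within $O(e^{-cK})$ of the right side. Let $K\to\infty$. ∎

## 5. The lower bound on Carnot groups

Both cases of Proposition 4.2 start from one identity. Let $u>0$ be a smooth solution of (3.1), and put $f=\log u$. Let $w\ge0$ have $\|w\|=1$ and $Xw\in L^2$. Test (3.1) against $w^2/u$ and complete the square:
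$$\int w^2\partial_tf=\varepsilon^{-2}\mathcal E(w)-\tfrac12\varepsilon^{-2}D^2-\varepsilon^{-1}\int w^2Vf,\qquad D=\|wXf-Xw\|.\tag{5.1}$$
Put $J(t)=\int w^2\log(u_t/w)$. Jensen's inequality gives
$$\langle w,u_t\rangle\ge e^{J(t)}.\tag{5.2}$$

*Proof of Proposition 4.2 for Theorem 2.* We may assume $I<\infty$. Let $w$ be the normalized dilate of $\psi$ supported in $\{N^2\le1-5/j\}$. Then $Uw=0$, $\mathcal E(w)=\lambda+O(\varepsilon^3)$, and $w\to\psi$ in $L^2$.

The fields $\hat V_t$ and $X_i$ have the same homogeneity. Hence, for smooth $g$,
$$\Big|\int w^2\hat V_tg\Big|\le q(\hat V_t)^{1/2}\|wXg\|.$$
The automorphism $\delta_{-1}$ preserves $w$ and reverses $\hat V_t$. So $\int w^2\hat V_tg=0$ whenever $g$ is $\delta_{-1}$-invariant.

Choose smooth invariant $w_l\ge0$ converging to $w$ in the form norm. Apply the last inequality to $g=f-\log(w_l+\eta)$. Letting $l\to\infty$ and then $\eta\downarrow0$ gives
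$$\Big|\int w^2\hat V_tf\Big|\le q(\hat V_t)^{1/2}D .$$

On the cube, $V-\hat V_t=\sum r_iX_i$ with $|r|\le C\varepsilon$. Also
$$\int w^2\,r\cdot Xf=\int w\,r\cdot(wXf-Xw)-\frac12\int w^2\operatorname{div}V .$$
Insert these in (5.1) and maximize over $D$:
$$J'\le\varepsilon^{-2}\mathcal E(w)+\frac1{2\varepsilon}\int w^2\operatorname{div}V+\frac12\big(q(\hat V_t)^{1/2}+C\varepsilon\big)^2 .$$
Take $u_{t_\varepsilon}=w_l+\eta$, integrate in time, and apply (5.2) at time $s_\varepsilon$. Since $\lim_lJ(t_\varepsilon)\ge0$, letting $l\to\infty$ and $\eta\downarrow0$ gives
$$\langle w,\mathcal U_{s_\varepsilon,t_\varepsilon}w\rangle\ge\exp\big(-\varepsilon^{-2}\lambda(t_\varepsilon-s_\varepsilon)-I-o(1)\big).$$
Lemma 3.1 and the boundedness of $\mathcal T_\varepsilon$ finish the proof. ∎

## 6. The lower bound in step two

Now the operator and the ball both change with time. We need estimates for $\Psi$ and $\partial_t\Psi$ that do not depend on the steepness of the wall.

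### 6.1 Geometry of the wall

The next lemma is a version with parameters of a theorem of Agrachev and Lee [AL], and we follow their idea. A stability estimate of this kind is also used in [BJT].

**Lemma 6.1.** *For $X,\tilde X$ in a $C^\infty$-compact family of step-two systems on $\mathbb T$, the functions $F_X=\min(d_X(0,\cdot)^2,9)$ satisfy*
$$|F_X(y)-F_{\tilde X}(\tilde y)|\le C\big(|y-\tilde y|+\|X-\tilde X\|_\infty\big).$$

*Proof.* A control of $L^2$ norm at most $3$, used in both systems, gives endpoints at distance at most $C\|X-\tilde X\|_\infty$. So it suffices to prove a uniform Lipschitz bound in $y$.

A continuous function whose proximal subgradients are bounded by $C$ is $C$-Lipschitz [CSW]. Let $p$ be a proximal subgradient of $F_X$ at $y$. If $F_X(y)=9$, then $p=0$. Otherwise take a minimizing control $u$ on $[0,1]$, so that $|u|\le3$. Let $e$ be the endpoint map. For some $C'$ and all small $v$,
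$$\|u+v\|^2\ge\|u\|^2+p\cdot(e(u+v)-y)-C'|e(u+v)-y|^2 .$$
Therefore
$$p\cdot De_u=2\langle u,\cdot\rangle,\qquad p\cdot D^2e_u(v,v)\le2\|v\|^2\quad\text{for }v\in\ker De_u.\tag{6.1}$$

Suppose that $|p|\to\infty$ along a sequence. Pass to a subsequence with $X\to\bar X$, $u\rightharpoonup\bar u$ and $p/|p|\to\bar p$. The flows of the controlled equations converge uniformly, together with their space derivatives. So $De_u$ and $D^2e_u$ converge in each fixed direction.

Thus $\bar p\cdot De_{\bar u}=0$. Moreover $\bar p\cdot D^2e_{\bar u}$ is not positive definite on any subspace of dimension $n+1$. Such a subspace would meet each $\ker De_u$ nontrivially, contradicting (6.1).

Goh's theorem [AL, §5] says that a covector which annihilates the image of $De$, and whose Hessian has finite index, annihilates all the fields and their first brackets. Applied to $-\bar p$, it contradicts the step-two condition. ∎

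Let $E$ be a smooth field on $\mathbb T$ equal to $y'\cdot\partial_{y'}+2y''\cdot\partial_{y''}$ on the cube. Where $F<4$ and $r$ is near $1$, we have $F^{\varepsilon,t}(\delta_ry)=r^2F^{r\varepsilon,t}(y)$. So Lemma 6.1 and (a) give, almost everywhere,
$$|\nabla F|\le C,\qquad|\partial_tF|\le C\omega_t,\qquad EF=2F+O(\varepsilon)\ \text{ on }\{F<4\}.$$
The same bounds hold for $F_j$ near $\{F=1\}$. In particular $EF_j\ge1$ wherever $\beta'(j(F_j-1))\ne0$. Hence, with constants independent of $\varepsilon,j,L$,
$$|\nabla U|\le C_0\,EU,\qquad|\partial_tU|\le C\omega_t\,EU.\tag{6.2}$$

### 6.2 Regularity up to the wall

For a smooth vector field $W$ and smooth $v$, integration by parts gives the Rellich identity
$$\int(WU)v^2=\sum_i\langle X_iv,[X_i,W]v\rangle-\int\operatorname{div}W\,\big(\tfrac12|Xv|^2+Uv^2\big)-2\langle Hv,Wv\rangle.\tag{6.3}$$

**Lemma 6.2.** *Put $[v]^2=\|v\|_{5/6}^2+\|Xv\|_{1/3}^2+\int(EU)v^2$. For smooth $v$,*
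$$[v]\le C(\|Hv\|_{1/3}+\|v\|).$$
*The constant depends on $U\ge0$ only through $C_0$.*

*Proof.* Put $f=Hv$ and $\Xi=(\|f\|_{1/3}+\|Xv\|_{1/3})\|v\|_{2/3}$. Then $\mathcal E(v)=\langle f,v\rangle\le\Xi$. A vector field maps $H^{2/3}$ to $H^{-1/3}$, so (6.3) gives
$$\int(EU)v^2\le C\Xi.\tag{6.4}$$

For $0<h\le1$ and $z\in\mathbb R^n$ with $|z|\le c_0h$, define
$$\theta(y)=e^{hE}(y)+z,\qquad\Theta v=v\circ\theta .$$
The curve $s\mapsto e^{sE}(y)+sz/h$, $0\le s\le h$, has velocity within $Cc_0$ of $E$. Fix $c_0$ with $Cc_0\le1/C_0$. By (6.2), $U$ is nondecreasing along this curve, so $U\circ\theta\ge U$.

The Jacobian of $\theta$ is $1+O(h)$. Consequently
$$\langle Uv,v-\Theta v\rangle\ge\frac12\int U\big(v^2-(\Theta v)^2\big)\ge-Ch\int Uv^2,$$
and, for every $g\in L^2$,
$$\langle g,g-\Theta g\rangle\ge\tfrac12\|g-\Theta g\|^2-Ch\|g\|^2 .$$
Since $\theta=\mathrm{id}+O(h)$ in every $C^l$, the chain rule also gives
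$$\|v-\Theta v\|_{-1/3}+\|[X_i,\Theta]v\|_{-1/3}\le Ch\|v\|_{2/3}.$$

Now test $Hv=f$ against $v-\Theta v$:
$$\langle f,v-\Theta v\rangle=\frac12\sum_i\langle X_iv,X_iv-\Theta X_iv\rangle-\frac12\sum_i\langle X_iv,[X_i,\Theta]v\rangle+\langle Uv,v-\Theta v\rangle .$$
The three preceding estimates give $\|Xv-\Theta Xv\|^2\le Ch\,\Xi$.

Take $h=|z|/c_0$ and apply this bound twice, with $z$ and with $0$. Subtract, and change variables by $e^{hE}$. The result is
$$\|(Xv)(\cdot+z)-Xv\|^2\le C|z|\,\Xi\qquad(|z|\le c_0).$$
Integrating against $|z|^{-n-2/3}dz$ gives $\|Xv\|^2_{1/3}\le C\Xi$. Hence
$$\|Xv\|_{1/3}\le C(\|f\|_{1/3}+\|v\|_{2/3}).$$
By (2.2) with $s=\frac13$, the norm $\|v\|_{5/6}$ satisfies the same bound. Since $\frac23<\frac56$, interpolation absorbs $\|v\|_{2/3}$ at the cost of $C\|v\|$. Together with (6.4), this proves the lemma. ∎

**Lemma 6.3.** *Uniformly in small $\varepsilon$, we have $[\Psi]\le C$ and, for a.e. $t$, $\|\partial_t\Psi\|_{-1/3}\le C\omega_t$.*

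*Proof.* By (2.2), $\|\Psi\|_{1/2}\le C$. Lemma 6.2 then gives $[\Psi]\le C$.

We first justify differentiation for fixed $\varepsilon$, writing $\lambda_t=\lambda^{\varepsilon,t}$. The hypoelliptic estimates
$$\|v\|_s\le C_{s,\varepsilon}\big(\|(H_t-\lambda_t)v\|_s+\|v\|\big)$$
hold uniformly in $t$, so $\Psi_t$ is bounded in $C^\infty$. The variational principle gives $|\lambda_t-\lambda_{t'}|\le C_\varepsilon|\int_t^{t'}\omega|$. Hence $(H_t-\lambda_t)\Psi_{t'}$ is $O_\varepsilon(|\int_t^{t'}\omega|)$ in every $H^s$. By the spectral gap and positivity, so is $\Psi_{t'}-\Psi_t$. Thus $t\mapsto\Psi_t$ is absolutely continuous in every $H^s$. Differentiating the eigenvalue equation gives
$$(H-\lambda_t)\dot\Psi=(\dot\lambda_t-\dot H)\Psi,\qquad\dot\Psi\perp\Psi .$$

Given a smooth $g$, let $v\perp\Psi$ solve $(H-\lambda_t)v=g-\langle g,\Psi\rangle\Psi$. The uniform gap and (2.2) give $\|v\|_{1/2}\le C\|g\|$. Lemma 6.2 then gives $[v]\le C\|g\|_{1/3}$. Finally,
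$$-\langle\dot\Psi,g\rangle=\langle\dot H\Psi,v\rangle=\frac12\sum_i\big(\langle\dot X_i\Psi,X_iv\rangle+\langle X_i\Psi,\dot X_iv\rangle\big)+\int\dot U\Psi v .$$
By (a) and (6.2), the absolute value of this is at most $C\omega_t[\Psi][v]\le C\omega_t\|g\|_{1/3}$. ∎

### 6.3 Proof of Proposition 4.2 for Theorem 1

Take $u_{t_\varepsilon}=\Psi^{\varepsilon,t_\varepsilon}$, and use (5.1) with the moving function $w=\Psi^{\varepsilon,t}$. Then $J(t_\varepsilon)=0$. With $g=\log(u/\Psi)$, we obtain
$$J'=\varepsilon^{-2}\lambda^{\varepsilon,t}+\frac1{2\varepsilon}\int\Psi^2\operatorname{div}V-\frac1{2\varepsilon^2}\int\Psi^2|Xg|^2+\frac1\varepsilon\langle r^\varepsilon,\Psi g\rangle,$$
where
$$r^\varepsilon=2V\Psi+\Psi\operatorname{div}V+2\varepsilon\dot\Psi .$$
Note that $r^\varepsilon\perp\Psi$. Define
$$q_t^\varepsilon=\sup\big\{\langle r^\varepsilon,\eta\rangle^2:\ \eta\perp\Psi,\ \ 2(\mathcal E(\eta)-\lambda^{\varepsilon,t}\|\eta\|^2)\le1\big\}.$$
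By (3.2), the last two terms in $J'$ add up to at most $\frac12q^\varepsilon_t$.

By the gap and (2.2), the admissible $\eta$ are bounded in energy and in $H^{1/2}$. Lemma 6.3 therefore gives $q_t^\varepsilon\le C\omega_t^2$, which is integrable. We claim that for a.e. $t$,
$$\limsup_{\varepsilon\to0}q_t^\varepsilon\le q_t(\hat V_t)\tag{6.5}$$
along any given sequence $\varepsilon\to0$.

The ground states converge to $\psi_t$ in $L^2$ and are bounded in $H^{5/6}$. So they converge in $H^{1/2}$. By Lemma 6.3 and (b), $r^\varepsilon\to2\hat V_t\psi_t$ strongly in $H^{-1/2}$.

By Lemma 3.2, every sequence of admissible $\eta$ has a subsequence converging weakly in $H^{1/2}$. Its limit $\eta$ lies in $\mathcal F_t$ and satisfies $2(\hat{\mathcal E}(\eta)-\hat\lambda_t\|\eta\|^2)\le1$. It remains to check that
$$\langle2\hat V_t\psi_t,\eta\rangle^2\le2q_t(\hat V_t)\big(\hat{\mathcal E}(\eta)-\hat\lambda_t\|\eta\|^2\big).$$
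For $\eta\in C_c^\infty(\hat B_t)$, this is the definition of $q_t$ applied to $g=\eta/\psi_t$. It extends to $\mathcal F_t$ by density, since $\mathcal F_t$ embeds in $H^{1/2}$. This proves (6.5).

Integrate $J'$ and use (b), (6.5) and Fatou's lemma. With (5.2), this gives
$$\liminf_{\varepsilon\to0}\langle\Psi^{\varepsilon,s_\varepsilon},\mathcal T_\varepsilon\Psi^{\varepsilon,t_\varepsilon}\rangle\ge e^{-I}.$$
The two ground states converge to $\psi_0$ and $\psi_T$, and $\mathcal T_\varepsilon$ is bounded. ∎

## 7. The added mass

We now prove the remaining assertions of Theorems 1 and 2.

**Positivity.** If $q(Z)=0$, then $\int\psi^2Zg=0$ for all smooth $g$. So the flow of $Z$ preserves the compactly supported measure $\psi^2dy$.

In Theorem 1 this flow is $y\mapsto(y',y''+sS_ty')$. In Theorem 2 it is the conjugation $y\mapsto e^{-sv}ye^{sv}$, which is $e^{-s\operatorname{ad}v}$ in exponential coordinates. If $Z\ne0$, almost every orbit is a nonconstant polynomial in $s$ and tends to infinity. This contradicts invariance. So $q(Z)=0$ exactly when $S_t=0$, respectively when $v$ is central.

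**Finiteness in step two.** For smooth $g$, put $\eta=\psi\,(g-\int\psi^2g)$. The ground state identity and the gap give
$$\hat{\mathcal E}(\eta)+\|\eta\|^2\le C\int\psi^2|\hat Xg|^2 .\tag{7.1}$$
In step two, $\psi$ and $\eta$ lie in $H^{1/2}$. Since $\operatorname{div}Z=0$,
$$\Big|\int\psi^2Zg\Big|=2|\langle Z\psi,\eta\rangle|\le2\|Z\psi\|_{-1/2}\|\eta\|_{1/2}.$$
This proves $q_t(Z_t)\le C|S_t|^2$. It also proves that $\mathcal A$ is finite for every gauge in step two.

**Finiteness for Folland's gauge in any step.** By (7.1) and the same integration by parts, it suffices to show that $X_v^R\psi\in L^2$.

Here the unit ball is $B=\{\Gamma>1\}$. The function $h=\min(\Gamma-1,1)_+$ is Euclidean Lipschitz, and it is superharmonic in $B$. We first prove that $\psi\le Ch$.

Let $G$ be the Green operator of $B$, and let $A_l=\{2^{-l-1}<h\le2^{-l}\}$ for $l\ge0$. By homogeneity of $\Gamma$, we have $|A_l|\le C2^{-l}$ and $G1_{A_l}\le C|A_l|^{2/Q}$. By superharmonicity, the process started at $y$ reaches $\overline{A_l}$ before leaving $B$ with probability at most $2^{l+1}h(y)$. The strong Markov property gives
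$$G1_{A_l}\le C2^{-2l/Q}\min(1,2^lh).$$
For $0\le\alpha\le1-1/Q$ it follows that
$$G(h^\alpha)\le C\sum_l2^{-l(\alpha+2/Q)}(2^lh)^{\alpha+1/Q}\le Ch^{\alpha+1/Q}.$$
Since $\psi=\lambda G\psi$ is bounded, $Q$ iterations give $\psi\le Ch$. In particular $\psi$ is continuous on the group.

For small $s>0$, put $f(y)=\psi(e^{sv}y)-\psi(y)$. It solves the eigenvalue equation in $B\cap e^{-sv}B$. Outside this set $|f|\le C_1s$, because $h$ is Lipschitz. So the function
$$f_1=\operatorname{sgn}(f)(|f|-2C_1s)_+$$
has compact support in $B\cap e^{-sv}B$, and $\|f-f_1\|\le Cs$. Testing the equation against $f_1$ gives
$$\hat{\mathcal E}(f_1)=\lambda\langle f,f_1\rangle\le\lambda\|f_1\|^2+Cs\|f_1\|.$$
Also $\langle f,\psi\rangle=-\frac12\|f\|^2$, since translation preserves the norm. The spectral gap now gives
$$\|f_1\|^2\le\langle f_1,\psi\rangle^2+Cs\|f_1\|\le C(s+\|f\|^2)^2+Cs\|f_1\| .$$
Hence $\|f\|\le Cs+C\|f\|^2$. Since $\|f\|\to0$ as $s\to0$, we get $\|f\|\le Cs$. Therefore $X_v^R\psi\in L^2$.

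This completes the proofs of Theorems 1 and 2. ∎

## 8. Proof of Theorem 3

Every tangent space is now the Heisenberg group, with
$$\hat X_1=\partial_1-\tfrac{y_2}2\partial_z,\qquad\hat X_2=\partial_2+\tfrac{y_1}2\partial_z .$$
Write $\lambda,\psi$ for its first eigenvalue and ground state. By rotation invariance and Section 7, $q_t(Z_t)=a|\dot\gamma_t|^2$ with $0<a<\infty$.

By Theorem 1, it suffices to prove that the first eigenvalue of $B(x,\varepsilon)$ satisfies
$$\Lambda(x,\varepsilon)-\lambda\varepsilon^{-2}\to-c\,\kappa(x),\tag{8.1}$$
and that the left side is bounded locally uniformly in $x$.

**Normal form.** Use the normal coordinates at $x$ of [BBL, §2], which locally depend smoothly on $x$. In them a rescaled orthonormal frame is
$$\hat X+\varepsilon^2R^\varepsilon,\qquad R^\varepsilon=R^0+O(\varepsilon),\qquad R^0=\tfrac12\mathsf q(y')\,(-y_2\partial_z,\ y_1\partial_z).$$
Here $\mathsf q$ is a quadratic form in $y'=(y_1,y_2)$ whose trace is a fixed multiple of $\kappa(x)$.

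Computing the bracket shows that Popp's density is $1-2\varepsilon^2\mathsf q+O(\varepsilon^3)$. Conjugating by its square root replaces Popp's measure with Lebesgue measure and adds the potential $-\varepsilon^2\operatorname{tr}\mathsf q+O(\varepsilon^3)$. This term has the required form, so we may use Lebesgue measure.

**Differentiating the eigenvalue.** Consider the systems $X^h=\hat X+hR^\varepsilon$, $0\le h\le\varepsilon^2$, extended to $\mathbb T$ as before. Rescaling by $\delta_r$ changes $X^h$ by $O(h|r-1|)$. So Lemma 6.1 gives $|\partial_hF|\le C$, and $EF=2F+O(h)$ on $\{F<4\}$.

As in Lemma 3.1, choose $j,L\ge\varepsilon^{-3}$ so that the soft eigenvalues $\lambda^h$ at $h=0$ and $h=\varepsilon^2$ are within $\varepsilon^3$ of the Dirichlet ones. Section 6.2 applies with $h$ in place of $t$, and gives
$$\partial_h\lambda^h=\sum_i\langle R_i^\varepsilon\Psi,X_i^h\Psi\rangle+\int\partial_hF_j\,d\nu^{\varepsilon,h},\qquad d\nu^{\varepsilon,h}=Lj\,\beta'(j(F_j-1))\Psi^2dy.\tag{8.2}$$
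Both terms, and the mass of $\nu^{\varepsilon,h}$, are bounded by $C[\Psi]^2\le C$. This gives the local boundedness in (8.1).

Let $\varepsilon\to0$, with any choice of $h\le\varepsilon^2$. By Lemmas 3.2 and 6.2:

- $\Psi\to\psi$ in $H^{2/3}$;
- $X^h\Psi\to\hat X\psi$ in $L^2$ and weakly in $H^{1/3}$;
- $\int U\Psi^2\to0$.

So the first term of (8.2) tends to $\sum_i\langle R_i^0\psi,\hat X_i\psi\rangle$. By (6.3), for every smooth field $W$,
$$\int WF_j\,d\nu^{\varepsilon,h}\to\mathcal R(W):=\sum_i\langle\hat X_i\psi,[\hat X_i,W]\psi\rangle-\int\operatorname{div}W\,\big(\tfrac12|\hat X\psi|^2-\lambda\psi^2\big).\tag{8.3}$$
Take $W=\zeta E$ with $\zeta$ smooth. It follows that $\nu^{\varepsilon,h}$ converges weakly to a measure $\nu$ on the Heisenberg unit sphere, given by $2\int\zeta\,d\nu=\mathcal R(\zeta E)$. This measure is universal and rotation invariant.

**The poles carry no mass.** By symmetry it suffices to consider the pole $p=(0,0,z_0)$, where $z_0=1/(4\pi)$. The upper half of the unit sphere is
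$$|y'|=\frac{2\sin(\theta/2)}\theta,\qquad z=\frac{\theta-\sin\theta}{2\theta^2},\qquad0<\theta\le2\pi.$$
So $|y'|\le C|z-z_0|$ on the sphere near $p$.

Take a cutoff $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and put
$$k_\rho=\chi\big(\rho^{-4}(|y'|^4+(z-z_0)^2)\big),\qquad W_\rho=k_\rho\partial_z+(\hat X_2k_\rho)\hat X_1-(\hat X_1k_\rho)\hat X_2 .$$
The brackets $[\hat X_i,W_\rho]$ are horizontal. Their coefficients, and $\operatorname{div}W_\rho$, are bounded by $C\rho^{-2}$. Hence
$$|\mathcal R(W_\rho)|\le C\rho^{-2}\int_{B(p,C\rho)}(|\hat X\psi|^2+\psi^2).$$

Let $\Gamma_p\asymp d(p,\cdot)^{-2}$ be the Green function of the group with pole $p$. Test the eigenvalue equation against $\psi\Gamma_l$, where the $\Gamma_l$ are smooth superharmonic functions increasing to $\Gamma_p$. This gives
$$\int|\hat X\psi|^2\Gamma_p\le2\lambda\int\psi^2\Gamma_p<\infty .$$
Therefore $\mathcal R(W_\rho)\to0$ as $\rho\to0$.

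On the part of the sphere inside $\operatorname{supp}W_\rho$ we have $|y'|\le C\rho^2$. So $|W_\rho|\le C$ there, uniformly in $\rho$. Near $p$ we have $W_\rho=\partial_z$, and $2z\,\partial_zF_j=EF_j-O(|y'|)\ge1$. So (8.3) gives
$$c_1\nu(\{p\})\le\mathcal R(W_\rho)+C\nu(\operatorname{supp}W_\rho\setminus\{p\}),$$
with $c_1>0$ independent of $\rho$. Letting $\rho\to0$ gives $\nu(\{p\})=0$.

**Conclusion.** A point off the $z$-axis is joined to $0$ by a unique Heisenberg minimizer, which is neither abnormal nor conjugate. Minimizers for nearby systems and endpoints converge to it, together with their Lagrange multipliers. By the implicit function theorem, $F_X(y)$ is $C^1$ in $(X,y)$ near such a point.

Hence $\partial_hF_j$ converges, locally uniformly off the axis, to the derivative of $F_X$ at $\hat X$ in the direction $R^0$. It is uniformly bounded, and $\nu$ does not charge the axis. So the second term of (8.2) also converges.

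The limit of (8.2) is thus a universal linear function of $\mathsf q$. It is rotation invariant, so it is a multiple of $\operatorname{tr}\mathsf q$. Averaging over $h\in[0,\varepsilon^2]$ proves (8.1). ∎

## 9. Proof of Theorem 4

Stop the process when it leaves a compact neighbourhood of $\gamma$. The Girsanov density that removes $b$ then has finite moments of every real order. By Hölder's inequality we may assume $b=0$.

Write $\Lambda(x,r)$ for the first Dirichlet eigenvalue of $B=B(x,r)$, and $p^B$ for the killed heat kernel. For $x$ in a compact set and $r$ small, $m$ is doubling [NSW]. Testing with $(r-d(x,\cdot))_+$ therefore gives $r^2\Lambda(x,r)\le C$.

Doubling and Jerison's Poincaré inequality [J] imply the parabolic Harnack inequality [SC]. We use its standard consequences
$$p^B_{r^2}\le\frac C{m(B)}\ \text{ on }B\times B,\qquad p^B_{r^2}\ge\frac{c_\eta}{m(B)}\ \text{ on }B'\times B',\qquad B'=B(x,(1-\eta)r).\tag{9.1}$$

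In privileged coordinates at any fixed point, the rescaled fields, densities and distances converge to those of the nilpotent approximation [Be]. The proof of Lemma 3.2, with Dirichlet conditions in place of $U$, then gives
$$r^2\Lambda(\gamma_t,r)\to\hat\lambda_t\quad\text{for each }t.\tag{9.2}$$
This limit is also noted in [EL, Remark 5.3]. We do not need it to be uniform in $t$.

Fix $K>2$ and $0<\eta<1/10$. Divide $[0,T]$ into intervals of equal length $\tau\in[K\varepsilon^2,(K+1)\varepsilon^2]$, and put $x_l=\gamma_{l\tau}$. Since $\gamma$ has finite energy, for small $\varepsilon$ it moves less than $\eta\varepsilon$ on each interval.

**Upper bound.** On the $l$-th interval, a path in the tube stays in $B(x_l,(1+\eta)\varepsilon)$. This ball lies in $B(\gamma_t,(1+2\eta)\varepsilon)$ for every $t$ in that interval. Use (9.1) on the first interval, and the $L^2$ norm of the killed semigroup on the others. This gives
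$$P_\varepsilon\le\varepsilon^{-C}\exp\Big(-\int_\tau^T\Lambda(\gamma_t,(1+2\eta)\varepsilon)\,dt\Big).$$

**Lower bound.** Put $r=(1-\eta)\varepsilon$ and $B=B(x_l,r)$. A path that stays in $B$ during the $l$-th interval stays in the tube.

By (9.1), the normalized ground state of $B'$ is at most $Cm(B)^{-1/2}$. So its integral is at least $C^{-1}m(B)^{1/2}$. Use (9.1) on the first and last $r^2$ units of time, and the spectral expansion on $B'$ in between. For $y,z\in B'$ this gives
$$p_\tau^B(y,z)\ge\frac{c_\eta^2}{m(B)^2}\iint p^{B'}_{\tau-2r^2}\ge\frac{c'_\eta}{m(B)}e^{-\tau\Lambda(x_l,(1-\eta)r)},$$
with $c'_\eta$ independent of $K$.

Integrate over $z\in B(x_{l+1},\varepsilon/4)\subset B'$, use doubling, and iterate over $l$. On the $l$-th interval, $B'\supset B(\gamma_t,(1-3\eta)\varepsilon)$. Hence
$$P_\varepsilon\ge\exp\Big(-\frac{C_\eta T}{K\varepsilon^2}-\int_0^T\Lambda(\gamma_t,(1-3\eta)\varepsilon)\,dt\Big).$$

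In both bounds, let $\varepsilon\to0$ using (9.2) and dominated convergence. Then let $K\to\infty$ and $\eta\to0$. ∎
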